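# Compensated integrability for viscous gases, and two-fluid flows below the exponent 9/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Serre's estimate $\rho^{1/3}P\in L^1$ for the three-dimensional Euler equations survives, without loss, the addition of any square-integrable viscous stress. Hence, for every $\gamma>1$, every finite-energy weak solution of the isentropic Navier–Stokes equations has density in $L^{\gamma+1/3}$, locally in space. This improves Lions' exponent $5\gamma/3-1$ for all $\gamma<2$. We deduce global existence of large weak solutions of the compressible two-fluid model for adiabatic exponents $\gamma_1,\gamma_2\ge 5/3$, which includes monatomic gases. The previous threshold was $9/5$. For the algebraic pressure closure with equal exponents, we lower the threshold from $3/2$ to $7/6$.

## 1. Introduction

Let $\Omega$ be the torus $\mathbb T^3$ or a bounded $C^{2,\nu}$ domain in $\mathbb R^3$. Let $T>0$ be arbitrary and $Q=(0,T)\times\Omega$. The one-velocity two-fluid model is

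$$
\partial_t\rho_i+\operatorname{div}(\rho_iu)=0\quad(i=1,2),\qquad
\partial_t(Ru)+\operatorname{div}(Ru\otimes u)+\nabla P(\boldsymbol\rho)=\operatorname{div}\mathbb S(u),
\tag{1}
$$

with $u=0$ on $\partial\Omega$. Here $\boldsymbol\rho=(\rho_1,\rho_2)$, $R=\rho_1+\rho_2$, and
$$\mathbb S(u)=\mu\nabla u+(\mu+\lambda)(\operatorname{div}u)I,\qquad \mu>0,\quad 2\mu+3\lambda\ge0.$$
Given $\kappa_i>0$ and $\gamma_i>1$, we consider the two standard pressure laws:

$$
\text{(A)}\quad \rho_1(\kappa_1/P)^{1/\gamma_1}+\rho_2(\kappa_2/P)^{1/\gamma_2}=1,\quad P(0)=0;
\qquad
\text{(B)}\quad P=\kappa_1\rho_1^{\gamma_1}+\kappa_2\rho_2^{\gamma_2}.
$$

Law (A) is the algebraic closure: the two phases have the same pressure, and the two summands are their volume fractions. The internal energy is $H(\boldsymbol\rho)=\int_0^1P(s\boldsymbol\rho)s^{-2}\,ds$.

*Finite-energy data* are functions $0\le\rho_{i,0}\in L^{\gamma_i}(\Omega)$ with positive total mass, and a momentum $m_0$ vanishing on $\{R_0=0\}$ with $|m_0|^2/R_0\in L^1$. A *finite-energy weak solution* consists of $0\le\rho_i\in L^\infty(0,T;L^{\gamma_i})$ and $u\in L^2(0,T;H^1_0)$ with the following properties. The continuity equations hold against $C^1_c([0,T)\times\overline\Omega)$ and the momentum equation against $C^1_c([0,T)\times\Omega)$, with their initial terms. Moreover, for a.e. $\tau$,

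$$
\int_\Omega\Big(\tfrac12R|u|^2+H(\boldsymbol\rho)\Big)(\tau)+\int_0^\tau\!\!\int_\Omega\mathbb S(u):\nabla u\le\int_\Omega\Big(\frac{|m_0|^2}{2R_0}+H(\boldsymbol\rho_0)\Big).
\tag{2}
$$

### Previous results

**Two fluids.** After work of Vasseur, Wen and Yu [VWY] on (B), Novotný and Pokorný [NP] proved existence for a class of laws including (A). They assumed $\gamma_1\ge9/5$ and $\rho_{2,0}\le \bar a\rho_{1,0}$, and posed the problem of reaching $3/2$. Wen [W] removed the comparison of the densities when $\gamma_1,\gamma_2\ge9/5$. To our knowledge $9/5$ has not been lowered since; see the recent account in [VZ]. For (A) with $\gamma_1=\gamma_2$, the system reduces to one solved for exponents above $3/2$ by Maltese et al. [M].

**One fluid, $P=\rho^\gamma$.** Existence is due to Lions [L] for $\gamma\ge9/5$, and to Feireisl, Novotný and Petzeltová [FNP] for $\gamma>3/2$. Hong, Peng and Zhu [HPZ] recently reached $\gamma>4/3$ on the torus, and state in a remark that this extends to bounded domains. Liu and Zhang [LZ] reached $\gamma>9/8$ on $\mathbb R^3$ through a fractional estimate on the momentum.

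**Integrability of the density.** The two-fluid theory needs $R\in L^2$ in space-time. Lions' bound $\rho\in L^{5\gamma/3-1}$ gives this when $\gamma\ge 9/5$. The bound of [HPZ] is $\rho\in L^r$ for $r<\gamma+1/6$, which does not lower that threshold. For inviscid flows, Serre [S] obtained $\rho^{1/3}P\in L^1$ from the positivity of the mass-momentum tensor. He noted that viscosity destroys this positivity.

### New results

Our main estimate requires no relation between the stress and the velocity, and no renormalization.

**Theorem 1.** *Let $O\subset\mathbb R^3$ be bounded and open, let $K\subset O$ be compact, and let $\gamma>1$ and $T,E>0$. Let $\rho\ge0$, $P\ge0$, $u$ and a matrix field $S$ be measurable on $(0,T)\times O$, with*
$$
\rho^\gamma\le E(1+P),\qquad
\int_0^T\!\!\int_O\big(\rho+\rho|u|^2+P+|S|^2\big)+\operatorname*{ess\,sup}_t\int_O\rho|u|\le E .
$$
*Suppose that, in the sense of distributions,*
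$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\operatorname{div}S .
$$
*Then*
$$
\int_0^T\!\!\int_K\rho^{1/3}(1+P)\le C(O,K,T,E,\gamma).
$$
*In particular $\rho\in L^{\gamma+1/3}((0,T)\times K)$.*

For $\gamma\ge5/3$ the density is therefore locally square integrable. By [DL], every finite-energy weak solution of the isentropic Navier–Stokes equations is then renormalized in the interior.

**Theorem 2.** *System (1) has a finite-energy weak solution for given finite-energy data in each of these cases:*

* *(a) law (A) or (B), with $\gamma_1,\gamma_2\ge5/3$;*
* *(b) law (A) or (B), with $\gamma_1\ge5/3$, $\gamma_2>1$, and $\rho_{2,0}\le\bar a\rho_{1,0}$ for some constant $\bar a\ge1$;*
* *(c) law (A), with $\gamma_1=\gamma_2>7/6$.*

Cases (a) and (c) allow vacuum and regions of either pure phase. Taking $\rho_{2,0}=0$ in (c) solves the one-fluid problem for $\gamma>7/6$, on the torus and with the no-slip condition.

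Case (c) goes past the value $3/2$ proposed in [NP]. For unequal exponents we do not reach that value: the range between $3/2$ and $5/3$ remains open. We also do not improve the one-fluid threshold $9/8$ of [LZ] on $\mathbb R^3$.

### The method

Serre tests the equations with the gradient of a convex solution of $\det D^2_{t,x}\psi=f$. The viscous term then requires $D_x^2\psi\in L^2$, which this equation does not provide. In [HPZ] the Hessian is capped at one level, at the price of half the gain.

We alternate two operations infinitely often: we cap the spatial Hessian at $2^j$, and we solve a Monge–Ampère obstacle problem below the capped function. Each step uses a little extra convexity in space and a large amount in time. This makes the set where the cap is active so small that the spatial Hessians stay bounded in $L^2$. The extra convexity in time is paired only with $\rho$, and the pressure absorbs it because $\gamma>1$.

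## 2. The test functions

Write $z=(t,x)\in\mathbb R^4$. For a $4\times4$ matrix $N$, let $N_x$ be its spatial $3\times3$ block. We use three classical facts; see [EG, Ch. 6], [G, Ch. 1] and [V, §4.1].

* A semiconvex function $w$ has a second-order Taylor expansion a.e. Its pointwise Hessian $D^2w$ is the density of the absolutely continuous part of its distributional Hessian, whose singular part is nonnegative. If two such functions agree on a set, their first and second derivatives agree a.e. on that set.
* For convex $w$, the Monge–Ampère measure $\mathrm Mw(U)=|\partial w(U)|$ has absolutely continuous part $\det D^2w\,dz$. It is weakly continuous under locally uniform convergence.
* On a ball, the equation $\mathrm Mw=f\,dz$, with $0\le f\in L^1$ and continuous boundary values, has a convex solution continuous up to the boundary. This solution lies above every convex $\tilde w$ with the same boundary values and $\mathrm M\tilde w\ge f\,dz$.

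Throughout this section $f\ge0$ is bounded, has compact support in $\mathbb R^4$, and satisfies $\int f\le1$.

**Proposition 3.** *Let $0<\sigma\le1/2$ and $\beta_j=2^{(1+2\sigma)j}$. There are constants $\bar\alpha,C$ depending only on $\sigma$, open sets $U_0\supset U_1\supset\cdots$, and Lipschitz semiconvex functions $v_J$ on $\mathbb R^4$ with the following properties. Put*
$$
\omega_J=\sum_{0\le j<J}\beta_j\mathbf 1_{U_j},\qquad N_J=D^2v_J+\operatorname{diag}(1+8\omega_J,\bar\alpha,\bar\alpha,\bar\alpha).
$$
*Then for every $J\ge0$:*

1. *$|U_J|\le2^{-(2+\sigma)J}$.*
2. *The distribution $D_x^2v_J$ is a function, and $\|\nabla_xv_J\|_\infty+\|D_x^2v_J\|_{L^2(\mathbb R^4)}\le C$. Also $|\partial_tv_J|^2\le4\omega_J$ a.e.*
3. *Almost everywhere, $N_J\ge0$. Moreover $\det N_J\ge f$ a.e. outside $U_J$, and $\operatorname{tr}(N_J)_x\ge2^J$ a.e. in $U_J$.*

Call $w$ a *subsolution* if it is convex on $\mathbb R^4$ and $\det D^2w\ge f$ a.e., or equivalently $\mathrm Mw\ge f\,dz$. The first lemma is of Alexandrov–Bakelman–Pucci type.

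**Lemma 4.** *Let $\phi:\mathbb R^4\to\mathbb R$ be convex and lie above a subsolution of superlinear growth. Then there is a largest subsolution $\psi\le\phi$, and*
$$\int_{\{\psi<\phi\}}\det D^2\phi\le1.$$

*Proof.* Subsolutions are closed under finite maxima, by locality of the Hessian, and under locally uniform limits. Let $\psi$ be the supremum of those below $\phi$. It is finite and convex. An increasing sequence of subsolutions below $\phi$ converges to it on a countable dense set, hence locally uniformly. So $\psi$ is a subsolution, and it is superlinear.

Let $U=\{\psi<\phi\}$. Around any point of $U$ take a ball $B$ with $\max_{\overline B}\psi<\min_{\overline B}\phi$. Solve $\mathrm Mw=f\,dz$ in $B$ with $w=\psi$ on $\partial B$. Then $\psi\le w\le\phi$ in $B$.

Extend $w$ by $\psi$ outside $B$. The extension is convex on each line, since $w\ge\psi$ gives the correct ordering of the one-sided slopes at $\partial B$. It is thus a subsolution, and maximality gives $w=\psi$. Therefore $\mathrm M\psi=f\,dz$ in $U$.

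Let $z\in U$ and $p\in\partial\phi(z)$. The function $y\mapsto\psi(y)-p\cdot y$ attains its minimum at some $z'$, and
$$
\psi(z')-p\cdot z'\le\psi(z)-p\cdot z<\phi(z)-p\cdot z\le\phi(z')-p\cdot z'.
$$
So $z'\in U$ and $p\in\partial\psi(z')$. Hence $\mathrm M\phi(U)\le\mathrm M\psi(U)\le1$. ∎

Call $w$ *$\Lambda$-semiconcave in $x$* if $w(t,\cdot)-\frac\Lambda2|\cdot|^2$ is concave for every $t$. The next lemma uses the Lasry–Lions envelope [LL] in the space variables only.

**Lemma 5.** *Let $\psi$ be convex on $\mathbb R^4$ and have a finite majorant that is $\Lambda$-semiconcave in $x$. Then it has a smallest such majorant $\mathcal E_\Lambda\psi$. This function is convex on $\mathbb R^4$, and $\Lambda$ is an eigenvalue of $D_x^2\mathcal E_\Lambda\psi$ a.e. on $\{\mathcal E_\Lambda\psi>\psi\}$.*

*Proof.* A finite concave function is the infimum of its affine majorants. So the smallest majorant is the infimum of the paraboloids with Hessian $\Lambda I$ lying above $\psi(t,\cdot)$:
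$$
\mathcal E_\Lambda\psi(t,x)=\inf_y\Big[c(t,y)+\tfrac\Lambda2|x-y|^2\Big],\qquad c(t,y)=\sup_\xi\Big[\psi(t,y+\xi)-\tfrac\Lambda2|\xi|^2\Big].
$$
The function $c$, with values in $(-\infty,\infty]$, is convex. Partial minimization preserves convexity, so $\mathcal E_\Lambda\psi$ is convex.

Let $(t,x_0)$ be a point of twice differentiability where $\mathcal E_\Lambda\psi>\psi$. The function $g=\frac\Lambda2|\cdot|^2-\mathcal E_\Lambda\psi(t,\cdot)$ is the largest convex minorant of the continuous function $G=\frac\Lambda2|\cdot|^2-\psi(t,\cdot)$, and $g(x_0)<G(x_0)$.

Suppose $D^2g(x_0)$ is positive definite, and let $l$ be the tangent affine function of $g$ at $x_0$. The sets $\{g<l+\varepsilon\}$ then shrink to $x_0$ as $\varepsilon\to0$. For small $\varepsilon$, the function $\max(g,l+\varepsilon)$ is a larger convex minorant of $G$, a contradiction. So $D^2g(x_0)$ is singular. ∎

*Proof of Proposition 3.* Set
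$$
\alpha_j=2^{-\sigma j/2},\qquad\bar\alpha=\sum_{j\ge0}\alpha_j,\qquad q_j=\tfrac12(\beta_jt^2+\alpha_j|x|^2),\qquad \bar q_j=q_0+\dots+q_j .
$$
Then
$$
D^2\bar q_j\le\operatorname{diag}(2\beta_j,\bar\alpha,\bar\alpha,\bar\alpha),\qquad\beta_{j+1}\le4\beta_j.\tag{3}
$$

**The iteration.** Start from $\phi_0=q_0=|z|^2/2$. Let $\psi_j$ be the largest subsolution below $\phi_j$, and put
$$\phi_{j+1}=\mathcal E_{2^{j+1}}\psi_j+q_{j+1}.$$

These functions are well defined. For large $C_1$, and then large $C_2$, the function $|z|^2/4+C_1\sqrt{1+|z|^2}-C_2$ is a superlinear subsolution below $\phi_0$. Since $2^j+\alpha_j\le2^{j+1}$, each $\phi_j$ is $2^{j+1}$-semiconcave in $x$. Lemma 5 then gives $\psi_j\le\mathcal E_{2^{j+1}}\psi_j\le\phi_j$. Finally, $\psi_j+q_{j+1}$ is a superlinear subsolution below $\phi_{j+1}$.

Define
$$v_j=\phi_j-\bar q_j,\qquad w_j=\psi_j-\bar q_j,\qquad U_j=\{w_j<v_j\},\qquad U_{-1}=\mathbb R^4.$$
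The comparisons just made give
$$w_j\le w_{j+1}\le v_{j+1}\le v_j\le v_0=0 .$$
Thus the sets $U_j$ decrease, and
$$
v_J=v_j=w_j\quad\text{outside }U_j,\qquad J\ge j.\tag{4}
$$

**Proof of 1.** Lemma 4 gives $|U_0|\le1$. For $j\ge1$,
$$U_j\subset\{w_{j-1}<v_j\}=\{\psi_{j-1}<\mathcal E_{2^j}\psi_{j-1}\}.$$
Put $M_j=D^2\mathcal E_{2^j}\psi_{j-1}\ge0$. By Lemma 5, $(M_j)_x$ has the eigenvalue $2^j$ a.e. on $U_j$. Since the determinant is affine in the time-time entry, a.e. on $U_j$ we have
$$
\det D^2\phi_j\ge\beta_j\det\big((M_j)_x+\alpha_jI\big)\ge\beta_j2^j\alpha_j^2=2^{(2+\sigma)j}.
$$
Lemma 4 now proves 1.

**Proof of 2.** If $w_0(z)=-h<0$, convexity gives
$$
\psi_0(z+y)\le\tfrac12\psi_0(z)+\tfrac12\phi_0(z+2y)=\phi_0(z+y)+\tfrac12(|y|^2-h).
$$
So $U_0$ contains a ball of radius $\sqrt h$, which forces $h\le1$. Hence $-1\le v_j\le0$ for all $j$.

For $j\ge1$, the function $v_j+\bar q_{j-1}=\mathcal E_{2^j}\psi_{j-1}$ is convex and $2^j$-semiconcave in $x$. By (3), in the sense of distributions,
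$$-\bar\alpha I\le D_x^2v_j\le2^jI,\qquad\partial_t^2v_j\ge-2\beta_{j-1}.$$
A function $g:\mathbb R\to[-1,0]$ with $g''\ge-b$ satisfies $|g'|^2\le2b$. Therefore
$$|\nabla_xv_j|^2\le2\bar\alpha,\qquad|\partial_tv_j|^2\le4\beta_{j-1}.$$
By (4), $v_J=0$ outside $U_0$, and $v_J=v_j$ on $U_{j-1}\setminus U_j$ for $j<J$. On $U_{J-1}$ we use the bounds for $v_J$ itself. Locality gives $|\partial_tv_J|^2\le4\omega_J$ and
$$\|D_x^2v_J\|_2^2\le C\sum_{j=1}^J4^j|U_{j-1}|\le C.$$

**Proof of 3.** On $U_{j-1}\setminus U_j$, with $0\le j\le J$, we have $v_J=\psi_j-\bar q_j$. There $\partial_t^2\bar q_j\le1+8\omega_J$ by (3). So $N_J\ge D^2\psi_j$ a.e. on this set, which gives $N_J\ge0$ and $\det N_J\ge f$.

On $U_J$, with $J\ge1$, we have $N_J\ge M_J$ in the same way. This gives positivity and the trace bound. For $J=0$ both are immediate, since $v_0=0$ and $\bar\alpha\ge1$. ∎

## 3. Proof of Theorem 1

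Replacing $P$ by $1+P$, we may assume $\rho^\gamma\le EP$. Constants below depend only on $O,K,T,E,\gamma$.

**Reflection in time.** Extend the fields to $(-T,2T)\times O$ by reflection at $t=0$ and $t=T$, with $\rho,P,S$ even and $u$ odd. For scalar and vector test functions $\varphi$ on this larger cylinder, respectively,
$$
\int\rho(\partial_t\varphi+u\cdot\nabla\varphi)=0,\qquad
\Big|\int\rho u\cdot\partial_t\varphi+(\rho u\otimes u+PI-S):\nabla\varphi\Big|\le C\|\varphi\|_\infty.\tag{5}
$$
Indeed, folding the integrals back to $(0,T)$ produces the test functions
$$\varphi^\pm(t)=\varphi(t)\pm\varphi(-t)\pm\varphi(2T-t),$$
with the minus sign for mass and the plus sign for momentum. Insert a time cutoff tending to $\mathbf 1_{(0,T)}$. In the mass equation its derivative contributes nothing in the limit, because $\varphi^-$ vanishes at $0$ and $T$. In the momentum equation it contributes at most $2E\|\varphi^+\|_\infty$.

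**Testing.** Consider the mass-momentum tensor
$$
A=\begin{pmatrix}\rho&\rho u^{\mathsf T}\\ \rho u&\rho u\otimes u+PI\end{pmatrix}\ge\operatorname{diag}(0,P,P,P),\qquad\det A=\rho P^3 .
$$
Fix $\zeta\in C_c^\infty((-T,2T)\times O)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[0,T]\times K$. For smooth $v$, use $\zeta^2\partial_tv$ and $\zeta^2\nabla_xv$ in (5) and add. The cutoff term from the mass equation satisfies
$$
2\zeta\rho\,|\partial_t\zeta+u\cdot\nabla\zeta|\,|\partial_tv|\le\zeta^2\rho|\partial_tv|^2+C\rho(1+|u|^2).
$$
We obtain
$$
\int\zeta^2A:D^2v\le C\big(1+\|\nabla_xv\|_\infty+\|D_x^2v\|_2\big)+\int\zeta^2\rho|\partial_tv|^2.\tag{6}
$$

Apply Proposition 3 with $3\sigma=1-1/\gamma$ and any admissible $f$. Inequality (6) also holds for $v_J$, with its pointwise Hessian. To see this, apply it to mollifications $v_J*\eta_\varepsilon$. The two norms do not increase, and the last integral converges by dominated convergence. On the left,
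$$D^2(v_J*\eta_\varepsilon)\ge(D^2v_J)*\eta_\varepsilon\ge-C_JI,$$
and the middle term converges a.e. Since $0\le A\in L^1$, Fatou's lemma applies.

Put $X_J=\int\zeta^2A:N_J\ge0$. Part 2 of the proposition gives
$$
X_J\le C+12\sum_{j<J}\beta_j\int_{U_j}\zeta^2\rho.\tag{7}
$$

**Absorption.** By part 3, $A:N_j\ge2^jP$ a.e. on $U_j$. Hence
$$\int_{U_j}(\zeta^2\rho)^\gamma\le E\int_{U_j}\zeta^2P\le E\,2^{-j}X_j.$$
Hölder's inequality and $|U_j|\le4^{-j}$ yield
$$
\beta_j\int_{U_j}\zeta^2\rho\le C\,2^{(1+2\sigma)j}\,(2^{-j}X_j)^{1/\gamma}\,4^{-j(1-1/\gamma)}=C\,2^{-\sigma j}X_j^{1/\gamma}.
$$
By (7), the finite number $Y_J=\max_{j\le J}X_j$ satisfies $Y_J\le C+CY_J^{1/\gamma}$. Since $\gamma>1$, we get $X_J\le C$, uniformly in $J$ and $f$.

**Conclusion.** By the arithmetic-geometric mean inequality, a.e. outside $U_J$,
$$A:N_J\ge4(\det A\,\det N_J)^{1/4}\ge4(\rho P^3f)^{1/4}.$$
Letting $J\to\infty$ gives $\int\zeta^2(\rho P^3f)^{1/4}\le C$.

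Take $g=\min(\rho^{1/3}P,k)\mathbf 1_{(0,T)\times K}$ and, if $g\ne0$, take $f=g/\int g$. Then $(\int g)^{3/4}\le C$. Let $k\to\infty$. ∎

## 4. Tools for the existence proof

**The pressure laws.** Both (A) and (B) have the following properties.

* (P1) $P$ is continuous on $[0,\infty)^2$ and comparable to $\rho_1^{\gamma_1}+\rho_2^{\gamma_2}$. The same then holds for $H$.
* (P2) $P$ is smooth on $(0,\infty)^2$, and $|\rho_i\partial_iP|+|\rho_i^2\partial_i^2P|\le CP$.
* (P3) $P$ is convex along rays from the origin.

For (B) these are clear. For (A), continuity and smoothness follow from strict monotonicity of the defining equation in $P$. Put $\theta_i=\rho_i(\kappa_i/P)^{1/\gamma_i}$. Both $\theta_i$ are at most $1$ and one is at least $1/2$, which gives (P1). With $\Gamma=(\theta_1/\gamma_1+\theta_2/\gamma_2)^{-1}>1$, differentiation gives
$$\rho_i\partial_iP=\Gamma\theta_iP,\qquad\rho_j\partial_j\theta_i=\theta_i(\delta_{ij}-\Gamma\theta_j/\gamma_i),$$
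and (P2) follows. Along a ray $a\mapsto a\boldsymbol\rho$ we have $dP/da=\Gamma P/a$, so $P/a$ increases. Also $\Gamma$ is nondecreasing, because $\theta_1/\theta_2$ is proportional to $P^{1/\gamma_2-1/\gamma_1}$. This proves (P3).

**Renormalization.** We use the DiPerna–Lions lemma [DL] in the following local form. Let $O$ be open. Suppose $u\in L^2(0,T;H^1_{\rm loc}(O))$, $h\in L^1(0,T;L^1_{\rm loc}(O))$, and $r\in L^2(0,T;L^2_{\rm loc}(O))$ has values in $[0,\infty)^N$. Suppose $\partial_tr+\operatorname{div}(r\otimes u)=h$ with initial value $r_0\in L^1_{\rm loc}$. Then for $b\in C^1([0,\infty)^N)$ with bounded gradient,
$$
\partial_tb(r)+\operatorname{div}(b(r)u)+\big(r\cdot\nabla b(r)-b(r)\big)\operatorname{div}u=\nabla b(r)\cdot h,\tag{8}
$$
with initial value $b(r_0)$.

When $\Omega$ has a boundary, let $d$ be the distance to it and let $\Sigma_\varepsilon=Q\cap\{d<\varepsilon\}$.

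**Lemma 6.** *Let $\rho_i\ge0$ in $L^1(Q)$ solve the continuity equations with $u\in L^2(0,T;H_0^1)$ and integrable data. Suppose $R\in L^2((0,T)\times K)$ for every compact $K\subset\Omega$. If $\partial\Omega\neq\emptyset$, suppose also that*
$$
\lim_{\varepsilon\to0}\frac1\varepsilon\int_{\Sigma_\varepsilon}R\,|u\cdot\nabla d|=0.\tag{9}
$$
*Let $F(\boldsymbol\rho)=R\,g(\rho_1/R)$ with $g\in C[0,1]$ and $F(0)=0$. Then $\int_\Omega F(\boldsymbol\rho(t))=\int_\Omega F(\boldsymbol\rho_0)$ for a.e. $t$.*

*Proof.* By uniform approximation we may assume $g\in C^1$. Apply (8) to $b=FR/(R+\eta)$, for which
$$\boldsymbol\rho\cdot\nabla b-b=\eta RF/(R+\eta)^2=O(\eta).$$
Letting $\eta\to0$ shows that $F(\boldsymbol\rho)$ solves the continuity equation in $[0,T)\times\Omega$. Test it with a function of time multiplied by $\min\{1,(2d/\varepsilon-1)_+\}$, and use (9). On the torus no cutoff is needed. ∎

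If $R\in L^2(Q)$, then (9) follows from Hardy's inequality $u/d\in L^2(Q)$.

**Lemma 7.** *Let $D$ be a ball and $1<s<\infty$. Suppose $a_n\rightharpoonup a$ in $L^2(0,T;L^{s'}(D))$, and $\frac d{dt}\int_Da_n\varphi$ is bounded in $L^2(0,T)$ for each $\varphi\in C_c^\infty(D)$. Suppose $g_n\rightharpoonup g$ in $L^2(0,T;L^s(D))$ and $g_n(t)\in\vartheta_n(t)\mathcal K$, where $\mathcal K\subset L^s(D)$ is compact and $\vartheta_n$ is bounded in $L^2(0,T)$. Then $a_ng_n\to ag$ in distributions.*

*Proof.* For each $\varphi\in C_c^\infty(D)$, we have $\int_D(a_n-a)\varphi\to0$ strongly in $L^2(0,T)$. Given a test function $\zeta$, the set $\mathcal K'=\{\zeta(t)k:t\in[0,T],\,k\in\mathcal K\}$ is compact. Approximating it by finite subsets of $C_c^\infty(D)$ gives
$$\sup_{k\in\mathcal K'}\Big|\int_D(a_n-a)k\Big|\to0\quad\text{in }L^2(0,T).$$
So $\iint\zeta(a_n-a)g_n\to0$, while $\iint\zeta a(g_n-g)\to0$ by weak convergence. ∎

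## 5. Proof of Theorem 2

In cases (a) and (b), put $\gamma=5/3$ and $W=R$. In case (c), put $\gamma=\gamma_1$ and $W=\kappa_1^{1/\gamma}\rho_1+\kappa_2^{1/\gamma}\rho_2$, so that $P=W^\gamma$. In every case $W$ is linear in $\boldsymbol\rho$ and comparable to $R$, and
$$
P\ge cW^\gamma-C,\qquad p:=\gamma+\tfrac13>\tfrac32.\tag{10}
$$
In case (b), the first inequality holds on the cone $\rho_2\le\bar a\rho_1$, where all our densities will lie. We pass to subsequences without comment.

### Step 1. Approximate solutions

Fix $\ell=4+\max\gamma_i$ and set
$$
P_n=P+\delta_nR^\ell,\qquad\delta_n=n^{-\ell-1},\qquad\rho_{i,0}^n=\min(\rho_{i,0},n)+\tfrac1n,\qquad m_0^n=\sqrt{R_0^n/R_0}\;m_0,
$$
with $m_0^n=0$ where $R_0=0$. These data lie in a cone $\{a_n^-\rho_1\le\rho_2\le a_n^+\rho_1\}$ with $0<a_n^-<a_n^+$. In case (b) we take $a_n^+=\bar a$.

We apply [NP, Theorem 1]; for the torus, see Remark 2.3 there. Its hypotheses hold, with both exponents equal to $\ell$, for a continuous pressure that is smooth in the open quadrant and satisfies the following on the cone:

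* it is nondecreasing along rays and is $O(R)$ near the origin;
* it lies between $cR^\ell-C$ and $C(1+R^\ell)$;
* its derivative in $\rho_2$ is $O(1+R^{\ell-1})$;
* its derivatives $\partial_1$ and $\partial_2^2$ grow at most polynomially away from the origin.

By (P1)–(P3), $P_n$ has these properties. The theorem gives a weak solution $(\boldsymbol\rho_n,u_n)$ of (1) with pressure $P_n$. It takes values in the cone, and $R_n\in L^\infty(0,T;L^\ell)$.

This solution satisfies (2) with internal energy $H_n(\boldsymbol\rho)-\rho_1H_n(1,\rho_2/\rho_1)$, where $H_n=H+\delta_nR^\ell/(\ell-1)$. By Lemma 6, the subtracted term has constant integral. So (2) holds with $H_n$. Its right side converges to the energy of the given data.

Write $m_n=R_nu_n$, and from now on write $P_n$ for $P_n(\boldsymbol\rho_n)$. Then $R_n|u_n|^2$ and $P_n$ are bounded in $L^\infty_tL^1_x$, and $u_n$ is bounded in $L^2_tH^1_x$. On the torus this last bound also uses the kinetic energy to control the mean of $u_n$. That is possible because conservation of mass and (10) give $R_n(t)\ge c$ on a set of measure at least $c$.

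Let $\boldsymbol\rho$ and $u$ be the weak limits. Theorem 1 gives, for every compact $K\subset\Omega$,
$$
\int_0^T\!\!\int_K\big(R_n^{1/3}P_n+R_n^p\big)\le C_K.\tag{11}
$$

### Step 2. The limit equations

Let $D\Subset\Omega$ be a small ball, and put $s=2p/(p-1)<6$. By Hölder's inequality,
$$\|R_n\|_{L^{s'}(D)}+\|m_n\|_{L^{s'}(D)}\le C\|R_n\|_{L^p(D)}^{1/2}.$$
The embedding $H^1(D)\subset L^s(D)$ is compact. Applying Lemma 7 twice, with $g_n=u_n$, gives
$$\rho_{i,n}u_n\to\rho_iu,\qquad m_n\otimes u_n\to Ru\otimes u$$
in distributions. The first convergence is also weak in $L^{2\gamma/(\gamma+1)}(Q)$, by the energy bound. So the continuity equations pass to the limit up to the boundary.

Put $q=5p/(3p+3)>1$. Interpolation with the kinetic energy bound gives
$$
\big\|R_n|u_n|^2\big\|_{L^q(D)}^q\le C\big(\|R_n\|_{L^p(D)}\|u_n\|_{L^6}^2\big)^{p/(p+1)},
$$
and the right side is bounded in $L^1(0,T)$.

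Since $P_n\le C(1+R_n^\ell)$, estimate (11) bounds $P_n$ in $L^{1+1/(3\ell)}((0,T)\times D)$. Let $\overline P$ be its weak limit. The artificial pressure tends to zero in $L^1$, because for every $k$,
$$\int_0^T\!\!\int_D\delta_nR_n^\ell\le C\delta_nk^\ell+Ck^{-1/3}.$$

Thus the momentum equation holds, with its initial term, with pressure $\overline P$. By exhaustion, $\overline P$ and $R|u|^2$ belong to $L^\infty(0,T;L^1(\Omega))$. By (10) and convexity, $\overline P\ge cR^\gamma-C$. It remains to identify $\overline P$.

### Step 3. Reduction to one variable

Consider cases (a) and (b), where $p=2$. Estimate (11) is only an interior bound, so we first prove (9) for the limit.

Let $\mathbf n\in C^1(\overline\Omega)$ equal $\nabla d$ near $\partial\Omega$. Test the limit momentum equation with $(\min(d,\varepsilon)-\eta)_+\mathbf n$, multiplied by a time cutoff tending to $\mathbf 1_{(0,T)}$. This field is $O(\varepsilon)$, and its gradient is $\mathbf 1_{\{\eta<d<\varepsilon\}}\mathbf n\otimes\mathbf n+O(\varepsilon)$. Letting $\eta\to0$ gives
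$$
\int_{\Sigma_\varepsilon}\big(R|u\cdot\mathbf n|^2+R^{5/3}\big)\le C\varepsilon+C\varepsilon^{1/2}\|\nabla u\|_{L^2(\Sigma_\varepsilon)}=o(\varepsilon^{1/2}).\tag{12}
$$
On $\Sigma_\varepsilon$ we have
$$
\frac{R|u\cdot\mathbf n|}{\varepsilon}\le\frac{|u|^2}{d^2}+\varepsilon^{-1/2}\big(R|u\cdot\mathbf n|^2+R^{5/3}\big).
$$
Indeed, if $R\le\varepsilon^{-3/2}$, use Young's inequality and $R^2\le\varepsilon^{-1/2}R^{5/3}$. Otherwise write $R=R^{1/2}R^{5/6}R^{-1/3}$ and use $R^{-1/3}\le\varepsilon^{1/2}$. Now (12) and Hardy's inequality prove (9).

Lemma 6 therefore applies to the limit as well as to the approximations, and we can use the argument of [VWY]. Let $y_n=\rho_{1,n}/R_n$ and $y=\rho_1/R$, both defined as $1$ on vacuum. Then
$$
\int_QR_n(y_n-y)^2=\int_Q\big(R_ny_n^2-2y\rho_{1,n}+y^2R_n\big)\longrightarrow T\int_\Omega\frac{\rho_{1,0}^2}{R_0}-\int_QRy^2=0.
$$
Hence
$$
\boldsymbol\rho_n-W_n\,(y,1-y)\to0\quad\text{in }L^1(Q).\tag{13}
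$$

In cases (a) and (b), put $\pi_z(a)=P\big(ay(z),a(1-y(z))\big)$. In case (c), put $\pi_z(a)=a^\gamma$. In every case $\pi_z$ is convex, vanishes only at $0$, and satisfies $\pi_z(a)\ge ca^\gamma-C$.

Let $\langle\cdot\rangle$ denote integration in $a$ against the Young measure of $W_n$ at $z$. In cases (a) and (b), (13) shows that the Young measure of $\boldsymbol\rho_n$ is carried by the ray through $(y,1-y)$. Since $P(\boldsymbol\rho_n)$ is locally equi-integrable, in all three cases
$$
P_n\,b(W_n)\rightharpoonup\langle\pi b\rangle\quad\text{locally, for bounded continuous }b.\tag{14}
$$
In particular $\overline P=\langle\pi\rangle$.

### Step 4. The effective viscous flux

The remaining steps follow Lions [L] and Feireisl [F]. We give the details because $\gamma$ may be below $3/2$.

Let $T_1$ be smooth and concave, with $T_1(a)=a$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. Put $T_k(a)=kT_1(a/k)$ for integers $k\ge1$. With a bar denoting a weak limit, we claim that a.e. in $Q$,
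$$
\mathcal D_k:=\langle\pi T_k\rangle-\langle\pi\rangle\langle T_k\rangle=(2\mu+\lambda)\Big(\overline{T_k(W)\operatorname{div}u}-\langle T_k\rangle\operatorname{div}u\Big).\tag{15}
$$

Take $\zeta\in C_c^\infty((0,T)\times D)$, and $\chi\in C_c^\infty(D)$ equal to $1$ near the spatial support of $\zeta$. By (8), $b_n=\chi T_k(W_n)$ solves
$$\partial_tb_n+\operatorname{div}(b_nu_n)=h_n,\qquad\|h_n(t)\|_2\le C_k\|u_n(t)\|_{H^1}.$$
Let $\Phi_n=\nabla\Delta^{-1}b_n$ on $\mathbb R^3$. It is bounded in $L^\infty_tW^{1,r}(D)$ for all finite $r$, and $\partial_t\Phi_n$ is bounded in $L^2_tL^6_x$. So $\Phi_n$ converges uniformly on $[0,T]\times D$ to $\Phi=\nabla\Delta^{-1}(\chi\langle T_k\rangle)$. Moreover,
$$
G_n:=\partial_t\Phi_n+(u_n\cdot\nabla)\Phi_n=\nabla\Delta^{-1}h_n+\mathcal C(u_n,b_n),
$$
where $\mathcal C(v,b)=(\nabla^2\Delta^{-1}b)v-\nabla\Delta^{-1}\operatorname{div}(bv)$.

Consider the functions $\mathcal C(v,b)$ with $\|v\|_{H^1(D)}\le1$ and $|b|\le\mathbf 1_D$. They form a precompact set in $L^s(D)$. Indeed, for $s<s_1<6$ we have $\|\mathcal C(v,b)\|_{L^s(D)}\le C\|v\|_{L^{s_1}(D)}$. Rellich's theorem thus reduces the claim to a single Lipschitz $v$. For such $v$, the operator $\mathcal C(v,\cdot)$ has a kernel of size $O(|x-x'|^{-2})$, so it is compact.

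The map $\nabla\Delta^{-1}:L^2(D)\to L^s(D)$ is also compact. The uniform convergence of $\Phi_n$ identifies the weak limit of $G_n$ as $G=\partial_t\Phi+(u\cdot\nabla)\Phi$. Lemma 7 gives $m_n\cdot G_n\to Ru\cdot G$ in distributions.

By the bounds of Step 2, $\zeta\Phi_n$ is an admissible test function for the approximate momentum equation, and $\zeta\Phi$ is admissible for the limit equation. Since $\nabla\Phi_n$ is symmetric, two integrations by parts in the viscous term give
$$
\int\zeta\Big[\big(P_n-(2\mu+\lambda)\operatorname{div}u_n\big)T_k(W_n)+m_n\cdot G_n\Big]=\int\Phi_n\cdot F_n.
$$
Here $F_n$ is a linear expression in $m_n$, $m_n\otimes u_n$, $P_n$ and $\nabla u_n$, whose coefficients are first derivatives of $\zeta$. It converges weakly in $L^1$.

The limit fields satisfy the same identity, with $\overline P$ and $\langle T_k\rangle$ in place of $P_n$ and $T_k(W_n)$. Comparing the two identities and using (14) proves (15).

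### Step 5. The limit is renormalized

Put $Y_k(a)=|T_k(a)-T_k(W)|$, so that $Y_k(a)\le|a-W|$. We have
$$
\mathcal D_k=\big\langle(\pi-\pi(W))(T_k-T_k(W))\big\rangle+\big(\langle\pi\rangle-\pi(W)\big)\big(T_k(W)-\langle T_k\rangle\big).
$$
The last product is nonnegative by Jensen's inequality. Convexity and $\pi(0)=0$ give $|\pi(a)-\pi(W)|\ge\pi(|a-W|)$. Therefore
$$
\mathcal D_k\ge\langle\pi(Y_k)Y_k\rangle\ge c\langle Y_k^{\gamma+1}\rangle-C.\tag{16}
$$
On the other hand, (15) gives
$$
\int_Q\mathcal D_k=(2\mu+\lambda)\lim_n\int_Q\big(T_k(W_n)-\langle T_k\rangle\big)\operatorname{div}u_n\le C\Big(\int_Q\langle Y_k^2\rangle\Big)^{1/2}.
$$
Together these yield
$$
\sup_k\int_Q\langle Y_k^{\gamma+1}\rangle<\infty.\tag{17}
$$
So $T_k(W)-\langle T_k\rangle$ is bounded in $L^{\gamma+1}(Q)$. It tends to zero a.e., and hence
$$
T_k(W)-\langle T_k\rangle\to0\quad\text{in }L^2(Q).\tag{18}
$$

If $\Omega$ has a boundary, extend densities and velocities by zero. The continuity equations, and (8) for $W_n$, then hold on $\mathbb R^3$. Lemma 7 identifies the limit of $T_k(W_n)u_n$, so
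$$\partial_t\langle T_k\rangle+\operatorname{div}(\langle T_k\rangle u)=\bar h_k,$$
with initial value $T_k(W_0)$. Here $\bar h_k$ is the weak $L^2$ limit of $\big(T_k(W_n)-W_nT_k'(W_n)\big)\operatorname{div}u_n$. These functions are bounded in absolute value by $2k\mathbf 1_{\{W_n\ge k\}}|\operatorname{div}u_n|$.

Let $b\in C^1([0,\infty))$ be constant on $[M,\infty)$. For $k\ge2M$, put $Z_k=Q\cap\{\langle T_k\rangle\le M\}$. On $Z_k\cap\{W_n\ge k\}$ we have $T_k(W_n)-\langle T_k\rangle\ge k/2$. By (17) and Chebyshev's inequality,
$$\limsup_n|Z_k\cap\{W_n\ge k\}|\le Ck^{-\gamma-1}.$$
Consequently
$$\int|b'(\langle T_k\rangle)\bar h_k|\le C\int_{Z_k}|\bar h_k|\le Ck^{(1-\gamma)/2}\to0.$$
Apply (8) to $\langle T_k\rangle$ and let $k\to\infty$. This shows that $W$ satisfies (8) with $h=0$ for every such $b$, up to the boundary and with initial value $b(W_0)$.

### Step 6. Strong convergence

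The function $L_k(a)=a\int_1^aT_k(r)r^{-2}\,dr$ is convex and satisfies $aL_k'-L_k=T_k$. It is a linear function plus a function $b$ that is constant for $a\ge3k$. Near zero, $L_k(a)=a\log a$. Using $b(\cdot+\eta)$ in Step 5 and letting $\eta\to0$, we may therefore renormalize with $L_k$. Testing with $T-t$ gives
$$
\int_QL_k(W)=T\int_\Omega L_k(W_0)-\int_Q(T-t)\,T_k(W)\operatorname{div}u.
$$
The same identity holds for $W_n$. The initial terms converge, and $\liminf_n\int_QL_k(W_n)\ge\int_QL_k(W)$ by convexity. Subtracting, and using (15) and (18), we get
$$
\int_Q(T-t)\,\mathcal D_k\le(2\mu+\lambda)\int_Q(T-t)\big(T_k(W)-\langle T_k\rangle\big)\operatorname{div}u\longrightarrow0\qquad(k\to\infty).
$$
By (16) and Fatou's lemma, $\langle\pi(|a-W|)\,|a-W|\rangle=0$ a.e. So the Young measure is the Dirac mass at $W$. Hence $W_n\to W$ in $L^1(Q)$, and
$$\overline P=\pi(W)=P(\boldsymbol\rho).$$

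Finally, $H(\boldsymbol\rho_n)\to H(\boldsymbol\rho)$ in measure. This follows from (13) in cases (a) and (b), and from $H=W^\gamma/(\gamma-1)$ in case (c). Integrate the approximate energy inequality against a nonnegative function of $\tau$. Fatou's lemma, the local weak convergence of $R_n|u_n|^2$, and lower semicontinuity of the dissipation give (2). ∎
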